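# On the second-order regularity of widely degenerate and infinity-harmonic functions in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study weak solutions of $\operatorname{div}\big((|Du|-\lambda)_+^{p-1}Du/|Du|\big)=0$ in open subsets of $\mathbb R^3$. For every $p>1$ and $\lambda>0$, we prove that the truncated gradient $(|Du|-\lambda)_+Du/|Du|$ belongs to $W^{1,2}_{loc}$. No power depending on $p$ is needed. The method does not rely on ellipticity, so it also reaches $p=\infty$: every infinity-harmonic function of three variables satisfies $\sqrt{|Du|}\in W^{1,2}_{loc}$. As a consequence, Sard's theorem holds for such functions. For smooth boundary data we obtain a global estimate whose constant is independent of $\lambda\ge0$ and $p\in[2,\infty]$.

## 1. Introduction

This paper deals with the equation

$$\operatorname{div}\Big((|Du|-\lambda)_+^{p-1}\frac{Du}{|Du|}\Big)=0\quad\text{in }\Omega,\tag{1.1}$$

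where $1<p<\infty$, $\lambda\ge0$ and $\Omega\subset\mathbb R^n$ is open. We also treat the equation obtained for $\lambda=0$ as $p\to\infty$,

$$\Delta_\infty u:=\langle D^2u\,Du,Du\rangle=0.\tag{1.2}$$

Viscosity solutions of (1.2) are called infinity-harmonic.

Equation (1.1) imposes nothing where $|Du|\le\lambda$. Second-order regularity is therefore sought for fields such as

$$H_\gamma(Du):=(|Du|-\lambda)_+^\gamma\frac{Du}{|Du|},$$

and the smaller $\gamma$ is, the stronger the statement. Brasco, Carlier and Santambrogio [BCS] proved that $H_{p/2}(Du)\in W^{1,2}_{loc}$. Ambrosio, Grimaldi and Passarelli di Napoli [AGP] allowed essentially sharp right-hand sides, for a field vanishing to higher order at $|Du|=\lambda$; see [X] for refinements. In these results the order of vanishing grows with $p$. The natural object is instead $H_1(Du)$, which reduces to $Du$ when $\lambda=0$ and is known to be continuous [SV, CF, BDGP].

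For $\lambda=0$, asking whether $H_1(Du)\in W^{1,2}_{loc}$ is the $W^{2,2}$ problem for $p$-harmonic functions. The answer is positive in the plane, and for $p<3+\frac2{n-2}$ [MW]; weighted versions are in [DPZZ, Sa, Ki]. The case $n=3$, $2<p<\infty$ was settled very recently in [X]. For (1.2), Koch, Zhang and Zhou [KZZ] proved that positive powers of $|Du|$ lie in $W^{1,2}_{loc}$ when $n=2$. We know of no result of this kind for (1.2) when $n\ge3$.

The obstruction is the same for both equations. Differentiating them produces the scalar curvature of the level sets of $u$. This term vanishes in the plane, but it has no sign for $n\ge3$. It is usually absorbed by the ellipticity, and the ellipticity ratio blows up as $|Du|\to\lambda^+$ or $p\to\infty$. We remove this obstruction in dimension three.

**Theorem 1.1.** *Let $n=3$, $1<p<\infty$ and $\lambda>0$. Let $u\in W^{1,p}_{loc}(\Omega)$ be a weak solution of (1.1). Then*
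$$H_1(Du)\in W^{1,2}_{loc}(\Omega,\mathbb R^3).$$

**Theorem 1.2.** *Let $u$ be infinity-harmonic in $\Omega\subset\mathbb R^3$. Then $\sqrt{|Du|}\in W^{1,2}_{loc}(\Omega)$ and $\langle D|Du|,Du\rangle=0$ a.e. There is an absolute constant $C$ such that, whenever $B_{2R}\Subset\Omega$,*
$$\int_{B_R}\big|D\sqrt{|Du|}\big|^2dx\le CR\,\sup_{B_{2R}}|Du|.\tag{1.3}$$

The full gradient cannot take the place of its modulus here. Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ is not in $W^{2,2}_{loc}$.

**Corollary 1.3.** *If $u$ is infinity-harmonic in $\Omega\subset\mathbb R^3$, then $u(\{Du=0\})$ has measure zero. Hence almost every level set of $u$ is a $C^{1,\alpha}$ surface.*

The proof of Theorem 1.2 uses the following global estimate.

**Theorem 1.4.** *Let $\Omega\subset\mathbb R^3$ be bounded, smooth and uniformly convex, and let $\psi\in C^\infty(\partial\Omega)$. Let $u\in W^{1,p}(\Omega)$ solve (1.1) with trace $\psi$, where $1<p<\infty$ and $\lambda\ge0$. Alternatively, let $u\in C(\overline\Omega)$ solve (1.2) with boundary values $\psi$, and put $p=\infty$, $\lambda=0$. Then*
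$$\int_\Omega\Big|D\big(\sqrt{|Du|}-\sqrt\lambda\big)_+\Big|^2dx\le\frac{C(\Omega)}{\min\{1,p-1\}}\,\|\psi\|_{C^3(\partial\Omega)}.$$

**Remark 1.5.** The results for $p=\infty$ use the $C^{1,\alpha}$ estimate of the recent preprint [O], stated as (R3) below. The results for finite $p$ do not. We do not treat nonzero right-hand sides, and our method gives nothing for $n\ge4$.

The starting idea is due to Stern [St] (see also [BKKS]): in dimension three, the level-set curvature in Bochner's formula can be handled by the Gauss–Bonnet theorem. This leads to Theorem 1.4. In a local estimate, however, the cut-off function creates the full second fundamental form of the level sets. Neither (1.1) nor (1.2) controls this quantity, and our main task is to avoid it.

To do so, we show that wherever the normal to the level sets avoids a direction, the cut-off terms involve only $Du$ and $D|Du|$. For (1.1), we prove that near the free boundary $u$ can be replaced by a monotone solution with the same flux, so that this condition holds. For (1.2), we compare $u$ with a smoothing adapted to its critical set. We apply Gauss–Bonnet to the smoothing and absorb the error by a Hardy-type inequality.

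Section 2 contains the differential identities and the topological estimate. Section 3 treats the regularized problems and proves Theorem 1.4. Theorem 1.1 is proved in Section 4. Theorem 1.2 and its corollary are proved in Section 5.

## 2. Preliminaries

### 2.1. Notation and known results

From now on $n=3$. The letters $C,c$ denote positive constants that may change from line to line. We use the following facts.

**(R1)** [CF, BDGP] Weak solutions of (1.1) with $\lambda>0$ are locally Lipschitz, and $H_1(Du)$ is continuous. Thus $P:=(|Du|-\lambda)_+$ is continuous and $S:=\{P>0\}$ is open. In $S$ the function $u$ is $C^1$, hence smooth by the classical theory.

**(R2)** [J] On bounded open sets, infinity-harmonic functions obey the comparison principle, and the Dirichlet problem with continuous data has a unique solution.

**(R3)** [O] There are $\alpha\in(0,1)$ and $C$ such that every bounded infinity-harmonic function in $B_1\subset\mathbb R^3$ satisfies
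$$\|Du\|_{L^\infty(B_{1/2})}+[Du]_{C^{0,\alpha}(B_{1/2})}\le C\operatorname{osc}_{B_1}u.$$

### 2.2. Differential identities

Let $u$ be smooth with $Du\ne0$. We set
$$r=|Du|,\qquad\nu=Du/r,\qquad D_T=D-\nu\,\partial_\nu.$$
Let $A$ be the shape operator of the level surfaces, extended by $A\nu=0$. Let $\mathcal H=\operatorname{tr}A=\operatorname{div}\nu$, and let $K=\frac12(\mathcal H^2-|A|^2)$ be the Gauss curvature. Then
$$\partial_j\nu=Ae_j+\nu_j\,D_Tr/r.\tag{2.1}$$
In particular $\partial_\nu\nu=D_Tr/r$. Since $\operatorname{div}(\partial_\nu\nu)=|A|^2+\partial_\nu\mathcal H$, we obtain
$$\operatorname{div}(\mathcal H\nu-D_Tr/r)=\mathcal H^2-|A|^2.\tag{2.2}$$
Multiplying by $r$ gives
$$G:=\frac{|D_Tr|^2}{r}-\mathcal H\,\partial_\nu r=2rK+\operatorname{div}(D_Tr-r\mathcal H\nu).\tag{2.3}$$
If $u$ solves $\operatorname{div}(g(r)\nu)=0$ with $g>0$, then $g\mathcal H=-g'\partial_\nu r$. Hence
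$$G=\frac{|D_Tr|^2}{r}+\frac{g'(r)}{g(r)}(\partial_\nu r)^2.\tag{2.4}$$

For a smooth unit vector field $e$, define
$$\mathbf B(e)_i=\tfrac12\,\epsilon_{ijk}\langle e,\partial_je\times\partial_ke\rangle.$$
This field represents the pull-back of the area form of $\mathbb S^2$. Therefore $\operatorname{div}\mathbf B(e)=0$ and $\langle\nu,\mathbf B(\nu)\rangle=K$.

**Lemma 2.1.** *There are smooth tensor-valued functions $Z,Y_1,Y_2$ of $(\nu,e)$, defined for $\langle\nu,e\rangle>-1$, with the following property. Let $u$ be smooth without critical points, and let $e$ be a smooth unit field with $\langle\nu,e\rangle\ge-\frac12$. Then for every test function $\phi$,*
$$\int\phi\,G=\mathcal N(u,e,\phi):=\int\Big(2\phi\langle Du,\mathbf B(e)\rangle-rZ:D^2\phi-\langle Y_1Dr+rY_2De,D\phi\rangle\Big).\tag{2.5}$$

*Proof.* Put $\tau=\langle\nu,e\rangle$ and $w_s=(1-s)e+s\nu$. Apply Cartan's homotopy formula to $w_s/|w_s|$. It gives $\mathbf B(\nu)-\mathbf B(e)=\operatorname{curl}\beta$, where
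$$\beta_j=\int_0^1\frac{\langle e\times\nu,\partial_jw_s\rangle}{|w_s|^3}\,ds=\frac{\langle e\times\nu,\partial_j\nu+\partial_je\rangle}{1+\tau}.$$
Here we used $|w_s|=|w_{1-s}|$ and $\int_0^1|w_s|^{-3}ds=2/(1+\tau)$. Consequently $rK=\langle Du,\mathbf B(e)\rangle+\operatorname{div}(\beta\times Du)$, and (2.3) becomes
$$G=2\langle Du,\mathbf B(e)\rangle+\operatorname{div}X,\qquad X=D_Tr-r\mathcal H\nu+2\beta\times Du.$$

Write $\equiv$ for equality up to terms that are linear in $Dr$ or in $r\,De$, with coefficients depending smoothly on $(\nu,e)$. Note that $r\,\partial_\nu\nu\equiv0$. Set $b=(e-\tau\nu)/(1+\tau)$. The rotation $J\xi=\xi\times\nu$ of the tangent plane satisfies $JAJ=A-\mathcal HI$. So (2.1) yields
$$\beta\times Du\equiv rJAJb=rAb-r\mathcal Hb.$$
With $m=\nu+2b$ we thus have $X\equiv-r\mathcal Hm+2rAb$. On the other hand,
$$\partial_j(r\,m\,\nu_j)\equiv r\mathcal Hm,\qquad D\big(r\log(1+\tau)\big)\equiv rAb.$$
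Therefore $X\equiv-\operatorname{div}(rZ)$ with $Z=m\otimes\nu-2\log(1+\tau)I$. Integrating by parts gives (2.5). ∎

The point is that $\mathcal N$ contains no second derivatives of $u$ other than $D|Du|$.

### 2.3. Total curvature of level surfaces

**Lemma 2.2.**

*(i) Let $\Sigma\subset\mathbb R^3$ be a compact orientable surface all of whose components have nonempty boundary. Then $\int_\Sigma K\le2\int_{\partial\Sigma}|k|$, where $k$ is the curvature vector of $\partial\Sigma$ in $\mathbb R^3$.*

*(ii) Let $v$ be smooth and without critical points in an open set $U$. Suppose that no level set of $v$ has a compact component, and let $K_v$ be the Gauss curvature of the level sets. Then for $0\le\phi\in C_c^\infty(U)$,*
$$\int\phi\,|Dv|K_v\le C\int\big(|D^2v||D\phi|+|Dv||D^2\phi|\big).$$

*Proof.* (i) The Euler characteristic of $\Sigma$ is at most the number of its boundary curves. By Fenchel's theorem each of these has total curvature at least $2\pi$. The geodesic curvature is bounded by $|k|$, so the claim follows from Gauss–Bonnet.

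(ii) Fix a level surface $\Sigma$. For a.e. $s>0$, part (i) applies to $\Sigma\cap\{\phi\ge s\}$. On the boundary of this surface,
$$|k|\le|A|+\frac{|\nabla_\Sigma^2\phi|}{|\nabla_\Sigma\phi|},\qquad|\nabla^2_\Sigma\phi|\le C(|D^2\phi|+|A||D\phi|).$$
Integrating in $s$ and using the coarea formula, we get $\int_\Sigma\phi K\le C\int_\Sigma(|A||D\phi|+|D^2\phi|)$. Now integrate over the levels of $v$ and use $|Dv||A|\le|D^2v|$. ∎

## 3. Estimates for regularized problems

We consider the equations
$$\operatorname{div}\Big(g(|Dv|)\frac{Dv}{|Dv|}\Big)=0,\tag{3.1}$$
where $g$ belongs to one of the two families
$$g_\varepsilon(r)=(r-\lambda)_+^{p-1}e^{-\varepsilon/(r-\lambda)_+}+\varepsilon r(1+r^2)^{\frac{p-2}2},\qquad g^{(j)}(r)=r\,(j^{-2}+r^2)^{\frac{j-2}2}.$$
Here $0<\varepsilon<1$ and $j\ge4$. In both cases $g(r)/r$ is a smooth positive function of $r^2$. The integrand $F(\xi)=\int_0^{|\xi|}g$ is smooth and nondegenerate, with standard growth of order $q=p$ or $q=j$. Its minimizers are therefore smooth in the interior [G, Chapter 8].

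Moreover $rg'\ge\kappa g$, where $\kappa=\min\{1,p-1\}$ for $g_\varepsilon$ and $\kappa=1$ for $g^{(j)}$. By (2.4), solutions satisfy
$$G\ge4\kappa\,|D\sqrt r|^2\quad\text{where }r>0.\tag{3.2}$$

**Proposition 3.1 (Monotone solutions).** *Let $\mathcal C=\mathbb R\times B'$, where $B'\subset\mathbb R^2$ is a disc. Let $w:\overline{\mathcal C}\to[-t_0,t_0]$ be Lipschitz and nondecreasing in $x_1$, with $w=\pm t_0$ for $\pm x_1$ large. Put $Q=\{x\in\mathcal C:|w|<t_0\}$. Let $v$ minimize $\int_{\mathcal C}F(Dv)$ among the functions in $w+W_0^{1,q}(\mathcal C)$ that equal $w$ a.e. outside $Q$. Then $v$ solves (3.1) in $Q$, and $\partial_1v>0$ there. For $\eta\in C_c^\infty(Q)$,*
$$\int\eta^2G\le\frac C\kappa\int|Dv|\,\big(|D\eta|^2+|\eta||D^2\eta|\big),\tag{3.3}$$
*where $G$ is computed for $v$ and $C$ is absolute.*

*Proof.* The minimizer is unique, and truncation shows that $|v|\le t_0$. For $h>0$, the translate $v_h=v(\cdot+he_1)$ is the minimizer associated with $w_h\ge w$.

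The function $\min\{v,v_h\}$ is admissible for $w$. Indeed, $v=-t_0\le v_h$ where $w=-t_0$, and $v=v_h=t_0$ where $w=t_0$. In the same way, $\max\{v,v_h\}$ is admissible for $w_h$. The energies of these two functions have the same sum as those of $v$ and $v_h$. By uniqueness, $v\le v_h$.

Thus $\partial_1v\ge0$ solves a linear elliptic equation in the connected open set $Q$. It is not identically zero, since $v$ passes from $-t_0$ to $t_0$. So it is positive.

We may now apply Lemma 2.1 with $e\equiv e_1$ and $\phi=\eta^2$:
$$\int\eta^2G\le C\int r\,|D^2(\eta^2)|+C\int|\eta||D\eta|\sqrt r\,|D\sqrt r|.$$
Young's inequality and (3.2) give (3.3). ∎

**Proposition 3.2 (Global estimate).** *Let $\Omega$ and $\psi$ be as in Theorem 1.4, and let $v$ solve (3.1) with $v=\psi$ on $\partial\Omega$. Then*
$$\int_\Omega\big|D\sqrt{|Dv|}\big|^2\le\frac{C(\Omega)}\kappa\|\psi\|_{C^3}.$$

*Proof.* The bounded slope condition gives $r=|Dv|\le L:=C(\Omega)\|\psi\|_{C^2}$, and $v\in C^\infty(\overline\Omega)$; see [G, Chapter 1] and [GT, Chapters 6 and 11]. For $\delta>0$ put
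$$W=\sqrt{r^2+\delta^2},\qquad X_\delta=\frac{D^2v\,Dv-\Delta v\,Dv}{W}.$$
Then
$$\operatorname{div}X_\delta=\frac{|D^2v|^2-(\Delta v)^2}{W}-\frac{|D^2v\,Dv|^2-\Delta v\,\Delta_\infty v}{W^3}.$$
The equation gives $|\Delta v|\le C_vr^2$, where $C_v$ may depend on $v$ and $g$. Hence $\operatorname{div}X_\delta\ge-C_vr$. By (2.3), $\operatorname{div}X_\delta\to G-2rK$ uniformly on compact sets where $r>0$.

Let $\Sigma_t=\{v=t\}$, and let $\mathcal B$ be a compact set of common regular values of $v$ and $\psi$. Let $\mathbf n$ be the outer normal. The divergence theorem and the coarea formula give
$$\int_{v^{-1}(\mathcal B)}G\le2\int_{\mathcal B}\int_{\Sigma_t}K\,dt+\limsup_{\delta\to0}\int_{\partial\Omega}\langle X_\delta,\mathbf n\rangle+C_v\int_{\mathbb R\setminus\mathcal B}\operatorname{Area}(\Sigma_t)\,dt.\tag{3.4}$$
By Sard's theorem, the last term tends to zero as $\mathcal B$ exhausts the regular values.

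By the maximum principle, regular level surfaces have no closed components. Write $\nabla'$ and $\Delta'$ for the operators of $\partial\Omega$. The curves $\partial\Sigma_t=\{\psi=t\}$ have curvature at most $C(\Omega)+|\nabla'^2\psi|/|\nabla'\psi|$. By Lemma 2.2(i) and the coarea formula on $\partial\Omega$, the first term on the right of (3.4) is at most $C\|\psi\|_{C^2}$.

It remains to estimate the boundary integral. Let $N=\partial_{\mathbf n}v$, and let $II\ge0$ be the second fundamental form of $\partial\Omega$. Then
$$W\langle X_\delta,\mathbf n\rangle=\langle\nabla'\psi,\nabla'N\rangle-N\Delta'\psi-II(\nabla'\psi,\nabla'\psi)-N^2\operatorname{tr}II.$$
Set $s=\sqrt{\delta^2+|\nabla'\psi|^2}$ and $\Lambda=\operatorname{arsinh}(N/s)$. We have $\nabla'N/W=\nabla'\Lambda+N\nabla's/(sW)$ and $|\Lambda|\le C(L/s)^{1/4}$. Integrating by parts,
$$\int_{\partial\Omega}\langle X_\delta,\mathbf n\rangle\le C\|\psi\|_{C^2}+CL^{1/4}\int_{\partial\Omega}|\Delta'\psi|\,s^{-1/4}.$$
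Let $f$ be a Cartesian component of $\nabla'\psi$. Testing $\Delta'f$ with $\int_0^f(t^2+\delta^2)^{-1/4}dt$ gives
$$\int_{\partial\Omega}|\nabla'f|^2s^{-1/2}\le\int_{\partial\Omega}\frac{|\nabla'f|^2}{(f^2+\delta^2)^{1/4}}\le2\int_{\partial\Omega}|f|^{1/2}|\Delta'f|\le C\|\psi\|_{C^3}^{3/2}.$$
Since $|\Delta'\psi|\le\sum_f|\nabla'f|$, the Cauchy–Schwarz inequality bounds the boundary integral by $C\|\psi\|_{C^3}$.

Thus $\int_{\{r>0\}}G\le C\|\psi\|_{C^3}$. Since $Dr=0$ a.e. on $\{r=0\}$, the claim follows from (3.2), applied to $\sqrt{r+\delta}$ with $\delta\to0$. ∎

**Lemma 3.3 (Convergence).** *Let $Q$ be bounded and open.*

*(i) Let $F_\varepsilon$ be the integrand associated with $g_\varepsilon$. Suppose that $w,v_\varepsilon\in W^{1,p}(Q)$ satisfy*
$$\int_QF_\varepsilon(Dv_\varepsilon)\le\int_QF_\varepsilon(Dw),\qquad\int_Q\langle H_{p-1}(Dw),Dv_\varepsilon-Dw\rangle=0.$$
*Then, as $\varepsilon\to0$, $Dv_\varepsilon$ stays bounded in $L^p$ and $(|Dv_\varepsilon|-\lambda)_+\to(|Dw|-\lambda)_+$ in measure.*

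*(ii) Suppose that $v_j$ solves (3.1) with $g=g^{(j)}$ and that $v_j\to u$ uniformly in $Q$. Then $u$ is infinity-harmonic and $Dv_j\to Du$ in $L^2_{loc}(Q)$.*

*Proof.* (i) Let $F_0(\xi)=\frac1p(|\xi|-\lambda)_+^p$. Since $1-e^{-t}\le t$, we have $|F_\varepsilon-F_0|\le C\varepsilon(1+|\xi|^p)$. This gives the $L^p$ bound, and also
$$\limsup_{\varepsilon\to0}\int_Q\big[F_0(Dv_\varepsilon)-F_0(Dw)-\langle H_{p-1}(Dw),Dv_\varepsilon-Dw\rangle\big]\le0.$$
Put $a=(|Dv_\varepsilon|-\lambda)_+$ and $b=(|Dw|-\lambda)_+$. The integrand is at least $\frac1p(a^p-b^p)-b^{p-1}(a-b)$. The claim follows from the strict convexity of $t^p$.

(ii) The equation reads
$$\Delta_\infty v_j+\frac{j^{-2}+|Dv_j|^2}{j-2}\Delta v_j=0.$$
So $u$ is a viscosity solution of (1.2), and $u\in C^1$ by (R3).

Let $B_s(x_0)\Subset Q$, $m=\sup_{B_s(x_0)}|Du|$ and $\delta>0$. Put $w=u+\delta(\frac34s-|x-x_0|)$. For large $j$, the set $\{v_j<w\}\cap B_s(x_0)$ contains $B_{s/2}(x_0)$ and is compactly contained in $B_s(x_0)$. Comparing the energies of $v_j$ and $w$ on this set gives
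$$\|Dv_j\|_{L^j(B_{s/2}(x_0))}\le|B_s|^{1/j}(m+\delta+1/j).$$
Since $Du$ is continuous, covering by small balls shows that $(|Dv_j|-|Du|)_+\to0$ in $L^2_{loc}$. Together with weak convergence, this gives strong convergence. ∎

**Proof of Theorem 1.4.** For $p<\infty$, solve (3.1) with $g=g_\varepsilon$ and datum $\psi$, and apply Lemma 3.3(i) with $w=u$. For $p=\infty$, use $g^{(j)}$. These solutions are equi-Lipschitz, so they converge uniformly to $u$ by Lemma 3.3(ii) and (R2). In both cases the estimate follows from Proposition 3.2 and lower semicontinuity. ∎

## 4. Proof of Theorem 1.1

By scaling we may take $\lambda=1$. Let $P$ and $S$ be as in (R1). In this section constants may depend on $p$.

We first show that $u$ has a well-defined direction of growth near $\partial S$. Let $x\in S$ and $B_s(x)\Subset\Omega$. We call a unit vector $\omega$

- a *forward direction at $(x,s)$* if $u(x+s\omega)\ge u(x)+s$;
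- a *backward direction at $(x,s)$* if $u(x-s\omega)\le u(x)-s$.

The word *direction* refers to either kind. The next lemma adapts comparison with cones [CEG] and the non-crossing of transport rays [EG].

**Lemma 4.1.** *Directions of both kinds exist at $(x,s)$. Moreover, let $x,x'\in S$ and $s/2\le s'\le s$. Suppose that $P\le\mu\le1$ in a ball containing $B_s(x)\cup B_{s'}(x')$. Then any directions $\omega$ at $(x,s)$ and $\omega'$ at $(x',s')$ satisfy*
$$|\omega-\omega'|^2\le C\big(\mu+|x-x'|/s\big).\tag{4.1}$$

*Proof.* Suppose that $u<u(x)+s$ on $\partial B_s(x)$. Then $\varphi=(u-u(x)-|\cdot-x|)_+$ has compact support in $B_s(x)$. Testing (1.1) with $\varphi$ gives $\int_{\{\varphi>0\}}P^p\le0$. This is impossible: since $|Du(x)|>1$, the open set $\{\varphi>0\}$ meets $S$. The backward case is symmetric.

Suppose that $\omega$ is forward and $\omega'$ is backward. Since $u$ is $(1+\mu)$-Lipschitz,
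$$s+s'-2|x-x'|\le u(x+s\omega)-u(x'-s'\omega')\le(1+\mu)\big(|s\omega+s'\omega'|+|x-x'|\big).$$
As $|s\omega+s'\omega'|^2=(s+s')^2-ss'|\omega-\omega'|^2$, we get (4.1). The opposite case is the same. Two directions of the same kind are compared through one of the other kind. ∎

**Lemma 4.2.** *Let $y\in S$ and $B_{2s}(y)\Subset\Omega$. Suppose that $P\le\mu\le\frac1{64}$ in $B_{2s}(y)$ and $P(y)\ge\mu/2$. Then every direction at $(y,s)$ lies within $C\mu^{1/4}$ of $e:=\nu(y)$.*

*Proof.* Let $z=(\partial_eu-1-\mu/4)_+$, extended by zero outside $S$. This function is locally Lipschitz. On $\Gamma=\{z>0\}\cap B_{2s}(y)$ we have $\mu/4\le P\le\mu$ and $|Du-e|\le C\sqrt\mu$.

In $S$, the derivative $\partial_eu$ solves $\operatorname{div}(\mathcal A\,D\partial_eu)=0$, where
$$\mathcal A=(p-1)P^{p-2}\,\nu\otimes\nu+\frac{P^{p-1}}{1+P}\,(I-\nu\otimes\nu).$$
On $\Gamma$, the form $\langle\mathcal A\xi,\xi\rangle$ is comparable to $\mu^{p-2}(\langle e,\xi\rangle^2+\mu|\xi|^2)$. Outside $\Gamma$ we have $Dz=0$ a.e., so there we may replace $\mathcal A$ by the latter form.

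Put $\ell=\sqrt\mu\,s$. Let $T$ be the ellipsoid centered at $y$ with semi-axis $\ell$ along $e$ and semi-axes $\sqrt\mu\,\ell$ across it. The affine map taking $T$ to a ball turns $z$ into a subsolution of a uniformly elliptic equation. By [GT, Theorem 8.17],
$$z(y)^2\le\frac C{|T|}\int_Tz^2.$$
Since $z(y)\ge\mu/4$ and $z\le\mu$, we get $|\Gamma\cap T|\ge c|T|$. The ellipsoid is covered by $C\mu^{-1/2}$ balls of radius $2\sqrt\mu\,\ell$. Hence there is $x\in\Gamma\cap T$ such that $B:=B_{4\sqrt\mu\ell}(x)$ satisfies $|\Gamma\cap B|\ge c|B|$.

Let $\omega$ be a forward direction at $(x,\ell)$. For $x+\xi\in B$,
$$u(x+\xi)\ge u(x)+\ell-(1+\mu)|\ell\omega-\xi|\ge u(x)+\langle\omega,\xi\rangle-C\mu\ell.$$
A backward direction lies within $C\sqrt\mu$ of $\omega$, and it gives the matching upper bound. By the divergence theorem, the mean of $Du$ over $B$ lies within $C\sqrt\mu$ of $\omega$. Since $|Du|\le1+\mu$, it follows that
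$$\int_B|Du-\omega|^2\le C\sqrt\mu\,|B|.$$
Restricting the integral to $\Gamma\cap B$ gives $|\omega-e|\le C\mu^{1/4}$.

Finally we use (4.1). Passing from $(x,\ell)$ to $(x,s)$ by dyadic steps changes the direction by at most $C\sqrt\mu\log(1/\mu)$. Passing from $(x,s)$ to $(y,s)$ changes it by at most $C\mu^{1/4}$, because $|x-y|\le\sqrt\mu\,s$. ∎

**Proposition 4.3.** *Let $x\in S$ and $B_{4s_0}(x)\Subset\Omega$. Suppose that $P\le\mu_*\le\frac1{64}$ in this ball. Then any two directions at $(x,h)$ and $(x,h')$, with $0<h,h'\le s_0$, differ by at most $C\mu_*^{1/4}$.*

*Proof.* Let $s_k=2^{-k}s_0$ and $\mu_k=\max_{\overline B_{4s_k}(x)}P$. Let $\omega_k$ be a direction at $(x,s_k)$. We claim that
$$k\le k',\quad\mu_{k'}\ge\mu_k/2\quad\Longrightarrow\quad|\omega_k-\omega_{k'}|\le C\mu_k^{1/4}.$$

Write $\mu=\mu_k$, and let $m$ be the least integer with $4\cdot2^{-m}\le\mu$. By (4.1), at most $m$ consecutive steps beyond the index $k$ change the direction by at most $Cm\sqrt\mu\le C\mu^{1/4}$. So we may assume that $k'-m>k$, and it suffices to compare $\omega_k$ with $\omega_{k'-m}$.

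Choose $y\in\overline B_{4s_{k'}}(x)$ with $P(y)=\mu_{k'}$. For $i\in\{k,k'-m\}$ we have $|x-y|\le\mu s_i$ and $B_{2s_i}(y)\subset B_{4s_k}(x)$. Lemma 4.2 and (4.1) give $|\omega_i-\nu(y)|\le C\mu^{1/4}$, which proves the claim.

Now divide the indices into consecutive blocks. A new block starts when $\mu_k$ first falls below half its value at the start of the current block. The errors from the blocks and from the steps between them form a geometric series, with sum at most $C\mu_*^{1/4}$. Intermediate scales are covered by (4.1). ∎

**Proof of Theorem 1.1.** *Step 1: a monotone solution with the same flux.* Let $x_0\in\partial S\cap\Omega$. We may assume that $x_0=0$ and $u(0)=0$.

Fix a small $\mu=\mu(p)$. Since $P$ is continuous, there is $s_0$ such that $P\le\mu$ in $B_{10s_0}\Subset\Omega$. Choose coordinates so that $e_1$ is a direction at $(x_*,s_0)$ for some $x_*\in S\cap B_{\mu s_0}$.

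By (4.1) and Proposition 4.3, all directions at $(x,h)$ lie within $\frac14$ of $e_1$ whenever $x\in S\cap B_{\mu s_0}$ and $h\le s_0$. Since $u$ is $2$-Lipschitz, for such $x$ and $h$ we have
$$u(x+he_1)\ge u(x)+h/2,\qquad u(x-he_1)\le u(x)-h/2.\tag{4.2}$$
By continuity, (4.2) also holds at $x=0$.

Take a cylinder $\mathcal C_R=\{|x_1|<R,\ |x'|<R/8\}\Subset B_{\mu s_0}$. By (4.2) at the origin, $\pm u(\pm R,x')\ge R/4$. Define
$$\bar u(x)=\max_{-R\le t\le x_1}u(t,x'),$$
and let $w$ be the truncation of $\bar u$ at $\pm R/8$. Extend $w$ by $\pm R/8$ for $\pm x_1\ge R$. Then $w$ satisfies the hypotheses of Proposition 3.1, and $0\in Q=\{|w|<R/8\}$.

We claim that
$$H_1(Dw)=H_1(Du)\quad\text{a.e. in }Q.\tag{4.3}$$
This is clear a.e. on $\{\bar u=u\}$, and this set contains $S\cap\mathcal C_R$ by (4.2).

Let $x\in Q$ be a point of differentiability of $\bar u$ with $\bar u(x)>u(x)$. Then $x\notin S$, and $\bar u$ is independent of $x_1$ near $x$. The maximum is attained at a point $z=(t,x')$ with $-R<t<x_1$. By (4.2), $z\notin S$, so $P(z)=0$. As $P$ is continuous,
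$$\bar u(x_1,y')\ge u(t,y')\ge\bar u(x)-(1+o(1))|y'-x'|\quad\text{as }y'\to x'.$$
Hence $|D\bar u(x)|\le1$, and both sides of (4.3) vanish. This proves the claim.

*Step 2: $P\in W^{1,2}_{loc}$.* Let $v_\varepsilon$ be given by Proposition 3.1 with $g=g_\varepsilon$. The function $v_\varepsilon-w$ lies in $W_0^{1,p}(\mathcal C_R)$ and vanishes outside $Q$. By (1.1) and (4.3), Lemma 3.3(i) applies.

By (3.2) and (3.3), $\sqrt{|Dv_\varepsilon|}$ is bounded in $W^{1,2}_{loc}(Q)$. Passing to the limit, $\sqrt{1+P}\in W^{1,2}_{loc}(Q)$. Since $P$ is bounded, it belongs to $W^{1,2}$ near $x_0$.

Near a point outside $\partial S$, the function $P$ is either smooth or zero. Therefore $P\in W^{1,2}_{loc}(\Omega)$.

*Step 3: the angular part.* In $S$, equation (1.1) reads $P\mathcal H=-(p-1)\partial_\nu P$. Let $\eta\in C_c^\infty(\Omega)$ and $P_\delta=(P-\delta)_+$ with $\delta>0$. Testing (2.2) with $\eta^2P_\delta^2$ gives
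$$\begin{aligned}\int\eta^2P_\delta^2|A|^2&=\int\eta^2P_\delta^2\mathcal H^2+\int\Big\langle D(\eta^2P_\delta^2),\mathcal H\nu-\frac{D_TP}{1+P}\Big\rangle\\&\le C\int\big(\eta^2|DP|^2+P^2|D\eta|^2\big).\end{aligned}$$
By (2.1), $|D(P_\delta\nu)|^2\le C(|DP|^2+P_\delta^2|A|^2)$. So $P_\delta\nu$ is bounded in $W^{1,2}_{loc}(\Omega)$. Letting $\delta\to0$ completes the proof. ∎

## 5. Proof of Theorem 1.2

In this section $u$ is infinity-harmonic and $r=|Du|$. All constants are absolute. We begin away from the critical set.

**Proposition 5.1.** *In the open set $\{r>0\}$ we have $\sqrt r\in W^{1,2}_{loc}$ and $\partial_\nu r=0$ a.e. Let $e$ be a smooth unit field with $\langle e,\nu\rangle>0$ on an open set $U\subset\{r>0\}$. Then*
$$4\int\phi\,|D\sqrt r|^2\le\mathcal N(u,e,\phi)\qquad\text{for all }0\le\phi\in C_c^\infty(U).\tag{5.1}$$

*Proof.* Both sides of (5.1) are linear in $\phi$ and independent of the choice of coordinates. So it suffices to work near a point $x_0$. For the first assertion we may take $e\equiv\nu(x_0)$.

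Normalize so that $x_0=0$, $u(0)=0$ and $e(0)=e_1$. Since $u\in C^1$, there are a thin cylinder around the origin and a number $t_0>0$ with these properties:

- $\partial_1u>0$ and $\langle e,e_1\rangle\ge\sqrt3/2$ in the cylinder;
- $u>t_0$ on its top, and $u<-t_0$ on its bottom.

Let $w$ be the truncation of $u$ at $\pm t_0$. Let $v_j$ be given by Proposition 3.1 with $g=g^{(j)}$. By minimality, the $v_j$ are bounded in $W^{1,4}$ of the cylinder, hence equicontinuous. They equal $u$ on $\partial Q$. By Lemma 3.3(ii) and (R2), $v_j\to u$ uniformly in $Q$ and $Dv_j\to Du$ in $L^2_{loc}(Q)$.

Write $r_j=|Dv_j|$ and $\nu_j=Dv_j/r_j$. By (3.2) and (3.3), $D\sqrt{r_j}\rightharpoonup D\sqrt r$ in $L^2_{loc}(Q)$. By (2.4) and (3.3),
$$\int\eta^2\frac{r_j^2}{j^{-2}+r_j^2}\,\big(\partial_{\nu_j}\sqrt{r_j}\big)^2\le\frac{C(\eta,u)}{j-2}.$$
In the limit this gives $\partial_\nu r=0$.

Finally, $\partial_1v_j>0$ implies $\langle\nu_j,e\rangle\ge-\frac12$. So Lemma 2.1 and (3.2) give (5.1) for $v_j$. In $\mathcal N(v_j,e,\phi)$, the weakly convergent factor $D\sqrt{r_j}$ is multiplied by $2\sqrt{r_j}\,Y_1(\nu_j,e)$, which converges strongly in $L^2_{loc}$. The other terms converge in $L^1$. Hence we may pass to the limit. ∎

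Now let $u$ be defined in a neighborhood of $\overline B_1$. Put
$$L=\sup_{B_1}r,\qquad d(x)=1-|x|,\qquad M(x,s)=\sup_{B_s(x)}r,\qquad E=\int_{B_1\cap\{r>0\}}d^2\,|D\sqrt r|^2.$$
If $B_{4s}(x)\subset B_1$, then (R3), scaling and a covering give
$$|Du(y)-Du(z)|\le C\,M(x,4s)\big(|y-z|/s\big)^\alpha\qquad\text{for }y,z\in B_{3s}(x).\tag{5.2}$$

Call a number $s=4^{-k}$ *admissible* at $x$ if $s\le d(x)/8$. Call it *rough* at $x$ if, in addition, $M(x,s)>2\inf_{B_s(x)}r$. Set
$$\Theta(x)=\sum_{s\text{ rough at }x}s^{-2}M(x,s).$$

**Lemma 5.2 (Hardy-type inequality).** *We have $\int_{B_1}d^2\,\Theta\le C(E+L)$.*

*Proof.* Call a rough scale *doubling* if $M(x,4s)\le32M(x,s)$. Suppose that $s$ is rough but not doubling, and that $4s$ is admissible. Then $4s$ is rough, and its term in $\Theta$ is at least twice that of $s$. Summing geometric series, we find
$$\Theta(x)\le2\sum_{s\text{ doubling at }x}s^{-2}M(x,s)+CL\,d(x)^{-2}.$$

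Let $s$ be doubling at $x$, and write $M=M(x,s)$. By (5.2), the ball $B_{2s}(x)$ contains two balls of radius $cs$, with $r\ge0.9M$ on one and $r\le0.6M$ on the other. Apply Poincaré's inequality to $\sqrt r$, truncated between $\sqrt{M/2}$ and $\sqrt M$. It gives
$$s^{-2}M\le Cs^{-3}\int_{B_{2s}(x)\cap\{M/2<r<M\}}|D\sqrt r|^2\,dy.$$
On $B_{2s}(x)$ the weights $d(y)$ and $d(x)$ are comparable. By Fubini's theorem, it suffices to show that each $y$ appears in these integrals for a bounded number of scales.

Suppose that $y$ appears for $(x,s)$ and for $(x',s')$, with $s'<s$. Then $B_{s'}(x')\subset B_{3s}(x)$ and $M(x,4s)\le64\,r(y)$. By roughness and (5.2),
$$\tfrac12r(y)\le\tfrac12M(x',s')\le\operatorname{osc}_{B_{s'}(x')}r\le C\,r(y)\,(s'/s)^\alpha.$$
Hence $s'\ge cs$, as required. ∎

**Proof of Theorem 1.2.** We first show that
$$E<\infty\quad\Longrightarrow\quad E\le CL.\tag{5.3}$$

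*Step 1: the scale of flatness.* Let $U=B_1\cap\{r>0\}$, and let $\delta$ be a small absolute constant to be fixed in Step 2. For $x\in U$, let $\rho(x)>0$ be the supremum of all $s\le d(x)/8$ such that
$$\operatorname{osc}_{B_s(x)}Du\le\delta\inf_{B_s(x)}r.$$
The function $\rho$ is $1$-Lipschitz, and $B_{\rho(x)}(x)\subset U$.

We claim that $r\rho^{-2}\le C(\Theta+Ld^{-2})$ in $U$. Let $\Lambda=\Lambda(\delta)$ be large, and choose $s=4^{-k}$ with $\Lambda\rho(x)\le s<4\Lambda\rho(x)$. If $s$ is not admissible, then $\rho(x)\ge c\,d(x)$ and the claim is clear. If $s$ is admissible but not rough, then (5.2) gives
$$\operatorname{osc}_{B_{2\rho(x)}(x)}Du\le C\Lambda^{-\alpha}\inf_{B_s(x)}r.$$
For large $\Lambda$ this contradicts the definition of $\rho(x)$. So $s$ is rough, and the claim follows. By Lemma 5.2,
$$\int_Ud^2\,r\rho^{-2}\le C(E+L)<\infty.\tag{5.4}$$

*Step 2: smoothing.* Take a Whitney partition of unity $\{\zeta_i\}$ on $U$. It is subordinate to balls $B_{\rho(x_i)/10}(x_i)$ with bounded overlap, and $|D^k\zeta_i|\le C\rho^{-k}$ for $k=1,2$. Let $\ell_i$ be the affine function tangent to $u$ at $x_i$, and put $v=\sum\zeta_i\ell_i$. Then
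$$|v-u|\le C\delta r\rho,\qquad|Dv-Du|\le C\delta r,\qquad|D^2v|\le Cr/\rho,$$
with $C$ independent of $\delta$. For small $\delta$, the field $e=Dv/|Dv|$ is smooth in $U$ and close to $\nu$, and $|De|\le C/\rho$.

We claim that no level set $\{v=t\}$ has a compact component $\Sigma\subset U$. Suppose that one does, and follow the flow of $e$ from $x\in\Sigma$ for times in $[-\rho(x)/2,\rho(x)/2]$. Along it, $u$ increases at a rate of at least $r(x)/2$. Also $|u(x)-t|<r(x)\rho(x)/4$ if $\delta$ is small. So $u=t$ at exactly one such time, which depends continuously on $x$.

Each flow line meets $\{v=t\}$ at most once. We thus obtain an embedded closed surface $\Sigma'\subset U\cap\{u=t\}$. It bounds a region in $B_1$, in which $u\equiv t$ by (R2). This contradicts $Du\ne0$ on $\Sigma'$, and proves the claim.

*Step 3: absorption.* Let $0\le\phi\in C_c^\infty(U)$, and let $K_v$ be as in Lemma 2.2. Since $\operatorname{div}\mathbf B(e)=0$,
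$$\int\phi\langle Du,\mathbf B(e)\rangle=\int\phi\,|Dv|K_v-\int(u-v)\langle D\phi,\mathbf B(e)\rangle.$$
We have $|\mathbf B(e)|\le C\rho^{-2}$, and Lemma 2.2(ii) applies to $v$ by Step 2. So (5.1) yields
$$\int\phi\,|D\sqrt r|^2\le C\int|D\phi|\Big(|Dr|+\frac r\rho\Big)+C\int r\,|D^2\phi|.\tag{5.5}$$

Take $\phi=(1-|x|^2)^2\chi_k$. Here $\chi_k\in C_c^\infty(U)$ equals $1$ on $\{\rho\ge2^{-k}\}$ and satisfies $0\le\chi_k\le1$ and $|D^j\chi_k|\le C\rho^{-j}$ for $j=1,2$. Since $\rho\le d$, the terms in (5.5) containing derivatives of $\chi_k$ are bounded by
$$C\int_{U\cap\{\rho\le2^{-k}\}}d^2\big(|D\sqrt r|^2+r\rho^{-2}\big).$$
This tends to zero by (5.4) and the assumption $E<\infty$. Applying the Cauchy–Schwarz inequality and (5.4) to the remaining terms, we obtain
$$E\le C\int_Ud\Big(\sqrt r\,|D\sqrt r|+\frac r\rho\Big)+CL\le CL^{1/2}(E+L)^{1/2}+CL.$$
This proves (5.3).

*Step 4: approximation.* After scaling, let $u$ be infinity-harmonic in a neighborhood of $\overline B_2$. Choose smooth functions $\psi_i\to u$ uniformly on $\partial B_2$, and let $u_i$ be their infinity-harmonic extensions. By (R2) and (R3), $Du_i\to Du$ uniformly on $\overline B_{3/2}$.

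Theorem 1.4 gives $\sqrt{|Du_i|}\in W^{1,2}(B_2)$. So (5.3), rescaled to $B_{3/2}$, applies to $u_i$:
$$\int_{B_1}\big|D\sqrt{|Du_i|}\big|^2\le C\sup_{B_{3/2}}|Du_i|.$$
Letting $i\to\infty$ gives (1.3). The identity $\langle D|Du|,Du\rangle=0$ was proved in Proposition 5.1. ∎

**Proof of Corollary 1.3.** The statement is local. So assume that $u$ is defined near $\overline B_1$, and let $Z_0=\{Du=0\}\cap\overline B_{1/2}$. For small $s=4^{-k}$, let $\{z_i\}$ be a maximal $s$-separated subset of $Z_0$. Then
$$|u(Z_0)|\le2s\sum_iM(z_i,s).$$

The balls $B_{s/2}(z_i)$ are disjoint. If $M(z_i,s)>0$ and $x\in B_{s/2}(z_i)$, then $4s$ is rough at $x$, and $M(x,4s)\ge M(z_i,s)$. Hence
$$|u(Z_0)|\le C\int_{\{x\,:\,4s\text{ rough at }x\}}d^2\,(4s)^{-2}M(x,4s)\,dx.$$
By Theorem 1.2 and Lemma 5.2, the right-hand side is the general term of a convergent series. It therefore tends to zero, and $|u(Z_0)|=0$. The statement about level sets follows from (R3) and the implicit function theorem. ∎

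## References

[AGP] P. Ambrosio, A. G. Grimaldi, A. Passarelli di Napoli, *On the second-order regularity of solutions to widely singular or degenerate elliptic equations*, arXiv (2024).

[BDGP] V. Bögelein, F. Duzaar, R. Giova, A. Passarelli di Napoli, *Higher regularity in congested traffic dynamics*, Math. Ann. 385 (2023).

[BCS] L. Brasco, G. Carlier, F. Santambrogio, *Congested traffic dynamics, weak flows and very degenerate elliptic equations*, J. Math. Pures Appl. 93 (2010).

[BKKS] H. Bray, D. Kazaras, M. Khuri, D. Stern, *Harmonic functions and the mass of 3-dimensional asymptotically flat Riemannian manifolds*, J. Geom. Anal. 32 (2022).

[CF] M. Colombo, A. Figalli, *Regularity results for very degenerate elliptic equations*, J. Math. Pures Appl. 101 (2014).

[CEG] M. G. Crandall, L. C. Evans, R. F. Gariepy, *Optimal Lipschitz extensions and the infinity Laplacian*, Calc. Var. Partial Differential Equations 13 (2001).

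[DPZZ] H. Dong, F. Peng, Y. R.-Y. Zhang, Y. Zhou, *Hessian estimates for equations involving p-Laplacian via a fundamental inequality*, Adv. Math. 370 (2020).

[EG] L. C. Evans, W. Gangbo, *Differential equations methods for the Monge–Kantorovich mass transfer problem*, Mem. Amer. Math. Soc. 137 (1999).

[GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[G] E. Giusti, *Direct Methods in the Calculus of Variations*, World Scientific, 2003.

[J] R. Jensen, *Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient*, Arch. Rational Mech. Anal. 123 (1993).

[Ki] S. Kim, *An effective improvement of weighted second-order regularity for scalar p-Laplace equations*, arXiv:2611.38914.

[KZZ] H. Koch, Y. R.-Y. Zhang, Y. Zhou, *An asymptotic sharp Sobolev regularity for planar infinity harmonic functions*, J. Math. Pures Appl. 132 (2019).

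[MW] J. Manfredi, A. Weitsman, *On the Fatou theorem for p-harmonic functions*, Comm. Partial Differential Equations 13 (1988).

[O] OpenAI, *Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions*, preprint (October 2026), github.com/openai/math.

[SV] F. Santambrogio, V. Vespri, *Continuity in two dimensions for a very degenerate elliptic equation*, Nonlinear Anal. 73 (2010).

[Sa] S. Sarsa, *Note on an elementary inequality and its application to the regularity of p-harmonic functions*, Ann. Fenn. Math. 47 (2022).

[St] D. Stern, *Scalar curvature and harmonic maps to $S^1$*, J. Differential Geom. 122 (2022).

[X] *Sharp source thresholds and higher-order Sobolev regularity for degenerate elliptic equations*, arXiv:2612.09698.
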